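# Anderson localisation for periodically driven quasi-one-dimensional random operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2017, Ducatez and Huveneers proved that Anderson localisation at strong disorder survives a time-periodic drive of sufficiently high frequency. We show that on the line and on strips no restriction on the frequency, the amplitude of the drive or the strength of the disorder is needed: the Floquet operator has pure point spectrum, and the propagator decays exponentially, uniformly in time. In particular, a disordered Thouless pump run at a non-zero frequency transports a bounded total charge.

The support of the single-site distribution is required to have positive Lebesgue measure. The distribution itself may be singular and, if the hopping is regular, even purely atomic. The proof adapts the single-scale argument by which Macera and Sodin pass from a fixed energy to all energies.

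## 1 Introduction

### 1.1 The operator, the propagator and quasi-energies

Let $W\ge1$, $T>0$ and $\Omega=2\pi/T$. Let $V_x$, $x\in\mathbb Z$, be real diagonal $W\times W$ matrices, all the diagonal entries of which are independent with common distribution $\mu$. We study the time-dependent operator

$$(H(t)\psi)(x)=a_x(t)\psi(x+1)+(b_x(t)+V_x)\psi(x)+a_{x-1}(t)^*\psi(x-1)$$

on $\ell_2(\mathbb Z\to\mathbb C^W)$, under the following assumptions.

**(A)** The $W\times W$ matrix functions $a_x,b_x$ are deterministic, measurable and $T$-periodic. Moreover, $\|a_x(t)\|\le1$, and $b_x$ is Hermitian and integrable over a period.

**(B)** The support of $\mu$ has positive Lebesgue measure, and $\int|v|^\kappa d\mu<\infty$ for some $\kappa\in(0,1]$.

**(C)** At least one of the following holds:

- **(C1)** $\mu$ is Hölder continuous. Decreasing $\kappa$, we then have $\mu(J)\le C|J|^\kappa$ for all intervals $J$.
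- **(C2)** The $a_x$ are absolutely continuous and invertible, and $a_x^{-1}$ and $\dot a_x+i(b_xa_x-a_xb_{x+1})$ are bounded uniformly in $x$ and $t$.

Any uniformly bounded hopping is reduced to $\|a_x\|\le1$ by rescaling time. The drive need not be homogeneous in space, and the assumptions are unaffected if $V$ is multiplied by a non-zero constant, however small. For uniform or Gaussian $\mu$, every drive satisfying (A) is allowed. The Anderson model in an alternating electric field ($a_x\equiv1$, $b_x(t)=xF\cos\Omega t$) satisfies (C2) for all $F$ and $\Omega$.

Let $U(t,t')$ be the propagator of $i\dot\psi=H(t)\psi$. To construct it, solve the on-site equations $i\dot u_x=(b_x+V_x)u_x$, $u_x(0)=1$, and sum the Dyson series for the bounded hopping $u_x^*a_xu_{x+1}$. The same series shows that the propagators $U_\Lambda$ of the restrictions to finite intervals $\Lambda$ converge strongly to $U$ as $\Lambda\uparrow\mathbb Z$. The unitary $U(T,0)$ is the Floquet operator.

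Following Howland [H] and Yajima [Y], we treat time as a coordinate. Let $\mathfrak h=L_2(\mathbb R/T\mathbb Z\to\mathbb C^W,\,dt/T)$ and $D_x=-i\frac{d}{dt}+b_x$. For Hermitian $V$, the operator $D_x+V$ is unitarily equivalent to $-i\frac d{dt}$ with a twisted boundary condition. Its spectrum therefore consists of $W$ arithmetic progressions of step $\Omega$, so that

$$D_x+V\ \text{ has at most }C_0(1+r)\text{ eigenvalues in any interval of length }2r, \tag{1}$$

with $C_0=C_0(W,T)$. For a finite interval $\Lambda$, the quasi-energy operator $K_\Lambda$ acts on $\ell_2(\Lambda\to\mathfrak h)$ by

$$(K_\Lambda\psi)_x=a_x\psi_{x+1}+(D_x+V_x)\psi_x+a_{x-1}^*\psi_{x-1},$$

where $\psi=0$ outside $\Lambda$. It is self-adjoint with compact resolvent, and $K_\Lambda\psi=\lambda\psi$ exactly when $e^{-i\lambda t}\psi(t)$ solves the Schrödinger equation in $\Lambda$. We write $G_\Lambda(x,y)$ for the blocks of $G_\Lambda=(K_\Lambda-z)^{-1}$, and $P_x$ for the projection onto the fibre over $x$.

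The constants $C,c>0$ depend only on $W$, $T$, $\mu$ and the bounds in (C2). They may change from line to line.

### 1.2 The main results

**Theorem 1.** *Assume (A)–(C). There is $\gamma>0$ such that, almost surely, $U(T,0)$ has pure point spectrum and an orthonormal basis of eigenvectors $\phi$ satisfying*
$$\limsup_{x\to\pm\infty}\frac1{|x|}\log\|\phi(x)\|\le-\gamma .$$

Without a drive, localisation at arbitrary disorder goes back to Goldsheid, Molchanov and Pastur [GMP]. Singular distributions were treated by Carmona, Klein and Martinelli [CKM] on the line and by Klein, Lacroix and Speis [KLS] on the strip. Single-scale proofs were given in [B+, JZ, GK] for $W=1$, and by Macera and Sodin [MS] for all $W$.

For driven systems, the results known to us are perturbative. Soffer and Wang [SW] proved that localisation at large disorder is stable under spatially localised periodic perturbations, and Bourgain and Wang [BW] extended this to quasi-periodic ones. The work closest to ours is that of Ducatez and Huveneers [DH], who allow a drive acting on every site, at strong disorder and above a threshold frequency. These three works apply in any dimension. Localisation at arbitrary disorder is known for the one-dimensional unitary Anderson model [HJS], in which the Floquet operator is by definition a particular band matrix multiplied by random phases. In our setting $U(T,0)$ is in general not a band matrix, and each of its entries depends on the whole potential.

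The low-frequency regime has been debated in the physics literature. Agarwal, Ganeshan and Bhatt [AGB] argued that a strongly driven chain remains localised. Wauters et al. [W+] reported a delocalisation transition of the Floquet states in a disordered Thouless pump, whereas [GTFA, VLCC] argued that these states are localised at every non-zero frequency. Under (A)–(C), Theorem 1 decides the question in favour of localisation. We deduce it from a dynamical statement.

**Theorem 2.** *Assume (A)–(C). For all $x,y\in\mathbb Z$,*
$$\mathbb E\sup_{t,t'\in\mathbb R}\|U(t,t')_{x,y}\|\le Ce^{-c|x-y|}.$$

In particular, all the moments of the position of a wave packet with compact initial support stay bounded in time. Another consequence is the absence of pumping.

**Corollary 1.1.** *Assume (A)–(C), and let $P_+$ be the projection onto $\{x>0\}$. Then*
$$\mathbb E\sup_t\|U(t,0)^*P_+U(t,0)-P_+\|_{\rm tr}<\infty .$$
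*Thus the charge carried across the origin is bounded, uniformly in time and in the initial one-particle density matrix $0\le\varrho\le1$.*

Indeed, the trace norm equals $\|[P_+,U]\|_{\rm tr}\le W\sum_{x\le0<y}(\|U_{x,y}\|+\|U_{y,x}\|)$.

Assumption (B) excludes the Bernoulli distribution. In Section 4 we show that, in contrast to the static case, the theorems cannot hold for all non-degenerate $\mu$ and all drives.

### 1.3 Main ingredients of the proof

The operator $K_\Lambda$ has the block Jacobi form studied in [MS]. However, the blocks are infinite-dimensional, $D_x$ is unbounded, $a_x$ need not be invertible, and there is no stationarity. We replace the theory of random matrix products by the following three propositions.

Fix a compact set $\Sigma\subset\operatorname{supp}\mu$ of positive Lebesgue measure, say $\Sigma\subset[-\rho_0,\rho_0]$. The first proposition provides almost opaque barriers with values in $\Sigma$.

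**Proposition 1.2.** *Assume (A)–(B). There is $M_0$ such that for every $\epsilon>0$ there are $\ell\ge3$ and $R\ge1$ with the following property. For every $E\in\mathbb R$ and every interval $\Lambda=[p,q]$ of $\ell$ sites, one can choose $v_p,\dots,v_q\in\Sigma$ so that, for $V_x=v_x\mathbb 1$ and $z=E$,*
$$\|G_\Lambda(p,q)\|=\|G_\Lambda(q,p)\|\le\epsilon,\qquad \|G_\Lambda(p,p)\|,\ \|G_\Lambda(q,q)\|\le M_0,\qquad\|G_\Lambda\|\le R .$$

The second one is a large deviation estimate at a fixed complex energy. Given $\Lambda$, call an interval $J\subset\Lambda$ *$(M,z)$-resonant* if
$$\|G_\Lambda(x,x)\|+\|G_\Lambda(x+1,x+1)\|>M\quad\text{whenever }x,x+1\in J .$$

**Proposition 1.3.** *Assume (A)–(B). There are $M\ge1$ and $s_0,c_0\in(0,1]$ such that for $0<\operatorname{Im}z\le s_0$ and $[j,j']\subset\Lambda$*
$$\mathbb P\big\{[j,j']\text{ is }(M,z)\text{-resonant}\ \big|\ V_x,\ x\notin(j,j')\big\}\le C\big(1+N_j^-(z)+N_{j'}^+(z)\big)e^{-c_0(j'-j)} .$$
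*Here $N^-_j(z)\ge0$ depends only on $(V_x)_{x\le j}$, $N_j^+(z)\ge0$ depends only on $(V_x)_{x\ge j}$, and $\mathbb E\,e^{cN_j^\pm(z)}\le C$.*

The third one is a Wegner-type estimate, used only in the case (C1).

**Proposition 1.4.** *Assume (A), (B) and (C1). For $\operatorname{Im}z>0$, $x\in\Lambda$ and $t>0$,*
$$\mathbb P\{\|\operatorname{Im}G_\Lambda(x,x)\|\ge t\}\le Ct^{-c}.$$

To pass from a fixed energy to all energies we use the idea of [MS, Section 2.3]. There the resonant energies of a box form few intervals, so it suffices to test their endpoints on a second, independent box. (Independence was used in a related way by von Dreifus and Klein [DK].) Here we cut an eigenfunction at the point where it is smallest. One side of the cut supplies a short list of test energies, and Proposition 1.3 is applied on the other side. The length of the list does not depend on the volume.

## 2 Proof of the main theorems

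### 2.1 Eigenfunctions with two peaks; the main technical proposition

By an *eigenpair* we mean a pair $(\lambda,\psi)$ with $K_\Lambda\psi=\lambda\psi$, $\|\psi\|=1$ and $\lambda\in[0,\Omega)$.

**Proposition 2.1.** *Assume (A)–(C). Let $x<y$ be points of a finite interval $\Lambda$, and set $n=y-x$ and $\tau=e^{-c_0n/16}$. Then*
$$\mathbb P\{\text{there is an eigenpair with }\|\psi_x\|\ge\tau\text{ and }\|\psi_y\|\ge\tau\}\le Ce^{-cn}.$$

We construct the test energies in Section 2.2, prove the proposition in Section 2.3, and deduce the theorems in Sections 2.4 and 2.5.

### 2.2 Test energies

For $0<s\le1$ let
$$\mathcal G(s)=\{ks+is:\ k\in\mathbb Z,\ 0\le k\le\Omega/s\},\qquad z(\lambda,s)=s\lfloor\lambda/s\rfloor+is .$$
For $\lambda\in[0,\Omega)$ we have $z(\lambda,s)\in\mathcal G(s)$ and $|z(\lambda,s)-\lambda|^2\le2s^2$.

**Claim 2.2.** *Let $A\ge1$ and $x\le j<y$. There is a set $Z^-_j(s)\subset\mathcal G(s)$ of at most $CA\tau^{-4}$ points, determined by $(V_k)_{k\le j}$, which contains $z(\lambda,s)$ for every eigenpair such that*
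$$\|\psi_x\|\ge\tau,\qquad\|\psi_j\|^2+\|\psi_{j+1}\|^2\le As .$$
*The same holds with $y$ in place of $x$, for a set $Z_j^+(s)$ determined by $(V_k)_{k>j}$.*

*Proof.* Let $\mathcal E$ be an orthonormal basis of the spectral subspace of $D_x+V_x$ for the interval $[-4/\tau,\Omega+4/\tau]$. By (1), $|\mathcal E|\le C/\tau$. Since $\|(D_x+V_x-\lambda)\psi_x\|\le2$, the component of $\psi_x$ orthogonal to $\mathcal E$ has norm at most $\tau/2$. Hence $|\langle e,\psi_x\rangle|^2\ge c\tau^3$ for some $e\in\mathcal E$.

Put $\Lambda^-=\Lambda\cap(-\infty,j]$ and $\widehat K=K_{\Lambda^-}-iP_j$. (An absorbing boundary condition is used in a similar way in Carmona's formula [C].) Regard $e$ as a vector supported at $x$, and let
$$m_e(z)=\langle e,(\widehat K-z)^{-1}e\rangle,\qquad\chi=\big((\widehat K-z)^{-1}\big)^*e .$$
If $\operatorname{Im}z=s$, then $\operatorname{Im}m_e(z)=s\|\chi\|^2+\|\chi_j\|^2$. The restriction $\psi^-$ of $\psi$ to $\Lambda^-$ satisfies
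$$(\widehat K-z)\psi^-=(\lambda-z)\psi^--\delta_j\otimes(a_j\psi_{j+1}+i\psi_j).$$
Pairing this with $\chi$ at $z=z(\lambda,s)$, we obtain
$$c\tau^3\le|\langle e,\psi_x\rangle|^2\le\big(\sqrt2\,s\|\chi\|+\sqrt{2As}\,\|\chi_j\|\big)^2\le4As\operatorname{Im}m_e(z).$$
Let $Z_j^-(s)$ consist of those $z\in\mathcal G(s)$ at which $4As\operatorname{Im}m_e(z)\ge c\tau^3$ for some $e\in\mathcal E$.

Each $m_e$ is a Herglotz function bounded by $1/\operatorname{Im}z$, so it is the Borel transform of a measure of mass at most one. Therefore
$$\sum_{z\in\mathcal G(s)}s\operatorname{Im}m_e(z)\le\sup_{u\in\mathbb R}\sum_{k\in\mathbb Z}\frac1{1+(u-k)^2}\le5,$$
and $|Z^-_j(s)|\le CA\tau^{-3}|\mathcal E|$. The set $Z_j^+(s)$ is obtained by reflection. ∎

### 2.3 Proof of Proposition 2.1

We may assume that $n$ is large. For an eigenpair with $\|\psi_x\|,\|\psi_y\|\ge\tau$, let
$$\alpha=\min_{x\le j<y}\big(\|\psi_j\|^2+\|\psi_{j+1}\|^2\big)\le1,$$
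and let $j$ be a point at which the minimum is attained. Set $\eta=e^{-n^4}$.

**The case $\alpha\ge\eta^2$.** Let $s$ be the largest integer power of $2$ not exceeding $\min(s_0,\alpha/4M)$, and let $z=z(\lambda,s)$. Then $\alpha\le As$ with $A=\max(8M,2/s_0)$. There are at most $Cn^4$ possible values of $s$, and the union $\mathcal G$ of the corresponding grids has at most $C\eta^{-2}$ points.

By the spectral theorem, $\operatorname{Im}G_\Lambda\ge\frac1{2s}\psi\psi^*$. Thus for $x\le k<y$
$$\|G_\Lambda(k,k)\|+\|G_\Lambda(k+1,k+1)\|\ge\frac\alpha{2s}>M,$$
so $[x,y]$ is $(M,z)$-resonant. By reflection it suffices to treat the case $y-j\ge n/2$. In view of Claim 2.2, the following event then occurs for some $j$ and $s$:

$$[j,y]\text{ is }(M,z)\text{-resonant for some }z\in Z_j^-(s). \tag{2}$$

Fix $j$ and $s$, and condition on the potential outside $(j,y)$. This fixes $Z^-_j(s)$, so Proposition 1.3 bounds the probability of (2) by
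$$C\tau^{-4}e^{-c_0n/2}\ \mathbb E\max_{z\in\mathcal G}\big(1+N_j^-(z)+N_y^+(z)\big).$$
The exponential moment bound and Jensen's inequality show that the expectation is at most $C\log|\mathcal G|\le Cn^4$. After summing over $j$ and $s$, the present case has probability at most $Cn^9e^{-c_0n/4}$.

**The case $\alpha<\eta^2$, under (C1).** Let $z=z(\lambda,\eta)$. By Claim 2.2 with $A=1$, we have $z\in Z_j^+(\eta)$. On the other side of the cut, $\|(K_{\Lambda^-}-z)\psi^-\|\le3\eta$. Taking $e=\psi_x/\|\psi_x\|$, we get
$$\tau\le3\eta\,\|G_{\Lambda^-}^*e\|=3\big(\eta\operatorname{Im}\langle e,G_{\Lambda^-}(x,x)e\rangle\big)^{1/2}.$$
Hence $\|\operatorname{Im}G_{\Lambda^-}(x,x)\|\ge\tau^2/9\eta$ at some point of $Z_j^+(\eta)$. For fixed $j$ this set is independent of $K_{\Lambda^-}$. By Proposition 1.4, the probability of the present case is at most $Cn\tau^{-4}(\eta/\tau^2)^c\le Ce^{-n}$.

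**The case $\alpha<\eta^2$, under (C2).** By (B), outside an event of probability $Cne^{-\kappa n}$ we have $\|V_k\|\le e^n$ for $|k-x|\le3n$. The following claim then shows that the present case does not occur for large $n$. Its proof is a discrete version of the logarithmic convexity argument of Agmon and Nirenberg [AN].

**Claim 2.3.** *Assume (C2), and that $\|V_k\|\le e^n$ for $|k-x|\le3n$. Then $\alpha\ge e^{-Cn^3}$.*

*Proof.* Let $\nabla_k=D_k+V_k-\lambda$, so that

$$\nabla_k\psi_k=-a_k\psi_{k+1}-a_{k-1}^*\psi_{k-1},\qquad k\in\Lambda. \tag{3}$$

By (C2), $a_k$ maps the domain of $\nabla_{k+1}$ into that of $\nabla_k$, and $\|\nabla_ka_k-a_k\nabla_{k+1}\|\le Ce^n$ for $|k-x|<3n$. The analogous statement holds for $a_k^*$.

Set $r_l=\max\{\|\psi_k\|:\ j-l\le k\le j+1+l\}$. Let $0\le l<n$, and let $k\in\Lambda$ be one of the points $j-l$, $j+1+l$. Applying $\nabla_k$ to (3) and using (3) once more, we find that $\|\nabla_k^2\psi_k\|\le Ce^nr_{l+2}$. Hence
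$$\|\nabla_k\psi_k\|^2=\langle\psi_k,\nabla_k^2\psi_k\rangle\le Ce^nr_lr_{l+2}.$$
Now solve (3) for the value of $\psi$ at the outer neighbour of $k$. Since the inverses of the hopping matrices are bounded and $r_l\le r_{l+2}$, we obtain
$$r_{l+1}^2\le Ce^nr_lr_{l+2}.$$
We have $r_n\ge\|\psi_x\|\ge e^{-n}$ and $r_{n+1}\le1$. Downward induction gives $r_l/r_{l+1}\ge e^{-n}(Ce^n)^{-(n-l)}$. The product of these inequalities yields $r_0\ge e^{-Cn^3}$, and $\alpha\ge r_0^2$. ∎

This completes the proof of Proposition 2.1. ∎

### 2.4 Dynamical localisation: proof of Theorem 2

Let $\phi^{(k)}$ be an orthonormal eigenbasis of $U_\Lambda(T,0)$, with eigenvalues $e^{-i\lambda_kT}$, $\lambda_k\in[0,\Omega)$. Set $\psi^{(k)}(t)=e^{i\lambda_kt}U_\Lambda(t,0)\phi^{(k)}$. Then $(\lambda_k,\psi^{(k)})$ are eigenpairs, and
$$U_\Lambda(t,t')=\sum_ke^{-i\lambda_k(t-t')}\psi^{(k)}(t)\psi^{(k)}(t')^*,\qquad\sum_k\|\psi^{(k)}_x\|^2=W .$$
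Define
$$Q(x,y)=\sum_k\|\psi^{(k)}_x\|\,\|\psi^{(k)}_y\|,\qquad Q_2(x,y)=\sum_k\|\psi^{(k)}_x\|^2\|\psi^{(k)}_y\|^2 .$$
We always have $Q_2\le W$, and $Q_2(x,y)\le2W\tau^2$ outside the event of Proposition 2.1. Thus $\mathbb EQ_2(x,y)\le Ce^{-c|x-y|}$. Inserting $1=\sum_w\|\psi_w^{(k)}\|^2$ and applying the Cauchy–Schwarz inequality, we get
$$\mathbb EQ(x,y)\le\sum_w\big(\mathbb EQ_2(x,w)\big)^{1/2}\big(\mathbb EQ_2(w,y)\big)^{1/2}\le Ce^{-c|x-y|}.$$

Write $|\cdot|$ for the norm of $\mathbb C^W$. Since $b_x+V_x$ is Hermitian, every eigenpair satisfies $\big|\frac d{dt}|\psi_x(t)|\big|\le|\psi_{x-1}(t)|+|\psi_{x+1}(t)|$. Consequently
$$\sup_t|\psi_x(t)|\le\|\psi_x\|+T\big(\|\psi_{x-1}\|+\|\psi_{x+1}\|\big),$$
and so
$$\sup_{t,t'}\|U_\Lambda(t,t')_{x,y}\|\le C\sum_{|x'-x|\le1,\ |y'-y|\le1}Q(x',y').$$
This proves the required bound for $U_\Lambda$, uniformly in $\Lambda$. Strong convergence and Fatou's lemma carry it over to $U$. ∎

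### 2.5 Spectral localisation: proof of Theorem 1

Let $\gamma$ be half the exponent in Theorem 2. Almost surely,
$$\sum_xe^{\gamma|x-y|}\sup_{k\in\mathbb Z}\|(U(T,0)^k)_{x,y}\|<\infty\quad\text{for all }y .$$
Hence the orbit of each coordinate vector under $U(T,0)$ is precompact, and the vector lies in the pure point subspace.

The projection onto the eigenspace of an eigenvalue $\zeta$ is the strong Cesàro limit of $\zeta^{-k}U(T,0)^k$. It therefore maps coordinate vectors to vectors that are $O(e^{-\gamma|x|})$. These span a dense subspace of the eigenspace, and the Gram–Schmidt procedure preserves the decay. ∎

## 3 Properties of the Green function

### 3.1 Preliminaries

For an operator $X$ and $r>0$, let $\nu(X;r)$ be the supremum of the dimensions of the subspaces of its domain on which $\|X\varphi\|\le r\|\varphi\|$. If $B$ is bounded and $F$ has finite rank, then

$$\nu(X+B+F;r)\le\nu(X;r+\|B\|)+\operatorname{rank}F. \tag{4}$$

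If $X^{-1}$ is compact, $\nu(X;r)$ is the number of singular values of $X^{-1}$ that are at least $1/r$. In that case

$$X^{-1}=B+F,\qquad\|B\|\le1/r,\qquad\operatorname{rank}F=\nu(X;r). \tag{5}$$

By (1), $\nu(D_x+V-z;r)\le C_0(1+r)$ for Hermitian $V$ and all $z\in\mathbb C$. We call $X$ *dissipative* if $\operatorname{Im}\langle\varphi,X\varphi\rangle\le0$ on its domain.

**Claim 3.1.** *Let $X$ be dissipative, and let $8k\delta\le1$. If $S\subset[-\rho,\rho]$ consists of $k$ points at mutual distances at least $8k\delta$, then*
$$\sum_{v\in S}\nu(X+v;\delta)\le\nu(X;2\rho+1).$$

*Proof.* For $v\in S$ let $\mathcal V_v$ be a finite-dimensional subspace on which $\|(X+v)\varphi\|\le\delta\|\varphi\|$. The form
$$\mathfrak q(\varphi',\varphi)=\tfrac i2\big(\langle\varphi',X\varphi\rangle-\langle X\varphi',\varphi\rangle\big)$$
is non-negative, and $\mathfrak q(\varphi,\varphi)\le\delta$ for unit vectors $\varphi\in\mathcal V_v$. For unit vectors $\varphi\in\mathcal V_v$ and $\varphi'\in\mathcal V_{v'}$, the Cauchy–Schwarz inequality gives
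$$|v-v'|\,|\langle\varphi',\varphi\rangle|\le2\delta+2|\mathfrak q(\varphi',\varphi)|\le4\delta .$$
Thus $|\langle\varphi',\varphi\rangle|\le1/2k$ if $v\ne v'$. It follows that for any $\varphi_v\in\mathcal V_v$
$$\tfrac12\sum\|\varphi_v\|^2\le\Big\|\sum\varphi_v\Big\|^2\le\tfrac32\sum\|\varphi_v\|^2 .$$
In particular, the sum of the subspaces is direct. For $\varphi=\sum\varphi_v$ we have
$$\|X\varphi\|\le\Big\|\sum v\varphi_v\Big\|+\delta\sum\|\varphi_v\|\le\big(\sqrt3\rho+\delta\sqrt{2k}\big)\|\varphi\|\le(2\rho+1)\|\varphi\|.\qquad∎$$

### 3.2 The number of resonant channels

Besides $\mathbb P$, we use an auxiliary law $\widetilde{\mathbb P}$ under which $V_x=v_x\mathbb 1$, with $v_x$ independent and uniformly distributed on $\Sigma$. In this subsection and the next, $z$ may be replaced by site-dependent numbers $z_x$ with $\operatorname{Im}z_x>0$.

Let $X_x^-=G_{\Lambda\cap(-\infty,x]}(x,x)^{-1}$ and $X_x^+=G_{\Lambda\cap[x,\infty)}(x,x)^{-1}$. These operators play the role of the matrices $X^\pm$ of [MS, Section 3.3]. Put
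$$\Gamma_x^-=a_{x-1}^*(X_{x-1}^-)^{-1}a_{x-1},\qquad\Gamma_x^+=a_x(X_{x+1}^+)^{-1}a_x^*,$$
with the convention that $\Gamma_x^\pm=0$ if $x\pm1\notin\Lambda$. The Schur complement formula reads

$$X^\pm_x=D_x+V_x-z_x-\Gamma_x^\pm,\qquad G_\Lambda(x,x)^{-1}=D_x+V_x-z_x-\Gamma_x^--\Gamma_x^+ . \tag{6}$$

The operators in (6) are dissipative and have compact inverses.

Fix two distinct density points $v',v''$ of $\Sigma$, and let $\delta_0=\min(1,|v'-v''|)/32$. Define
$$N_x^\pm=\nu(X_x^\pm;\delta_0),$$
with $N_x^\pm=0$ for $x\notin\Lambda$. The next claim shows that these numbers are typically bounded. It is our substitute for the finite width of the strip.

**Claim 3.2.** *There are $C_1$ and $\theta<1$ such that, for every value of the potential, $N_x^-\le N_{x-1}^-+C_1$. Under both $\mathbb P$ and $\widetilde{\mathbb P}$,*
$$\mathbb E[N^-_x\mid V_k,\ k<x]\le\theta N^-_{x-1}+C_1,\qquad\mathbb E\,e^{cN_x^-}\le C .$$
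*The reflected statements hold for $N^+$.*

*Proof.* Write $X_x^-=Y+V_x$, where $Y$ depends only on $(V_k)_{k<x}$. Let $C_1=C_0(2+2\rho_0+1/\delta_0)$. By (1), (4) and (5),
$$\nu(Y+V;2\rho_0+1)\le N_{x-1}^-+C_1$$
for every Hermitian $V$. This gives the first assertion.

By Claim 3.1, one of the points $v\in\{v',v''\}$ satisfies $\nu(Y+v;2\delta_0)\le\frac12(N_{x-1}^-+C_1)$. With conditional probability at least some $\pi_0>0$ we have $\|V_x-v\|\le\delta_0$, and then $N_x^-\le\frac12(N_{x-1}^-+C_1)$. This gives the second assertion, with $\theta=1-\pi_0/2$.

Using $e^{cN/2}\le\frac12(1+e^{cN})$, we also obtain
$$\mathbb E\,e^{cN_x^-}\le e^{cC_1}\big(\theta\,\mathbb E\,e^{cN_{x-1}^-}+1\big).$$
Choose $c$ so that $\theta e^{cC_1}<1$, and iterate from the left end of $\Lambda$. ∎

### 3.3 Wegner-type estimates: proof of Proposition 1.4

Let $Y$ be dissipative, and let $k=\nu(Y;2\rho+1)+1<\infty$. If $8k\delta\le1$, Claim 3.1 shows that the set

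$$\{v\in[-\rho,\rho]:\ \nu(Y+v;\delta)\ge1\} \tag{7}$$

does not contain $k$ points at mutual distances at least $8k\delta$. It is therefore covered by $k$ intervals of length $16k\delta$.

Write $G_\Lambda(x,x)=(Y+V_x)^{-1}$ as in (6). Then $Y$ is independent of $V_x$, and for every Hermitian $V$

$$\nu(Y+V;r)\le N_{x-1}^-+N_{x+1}^++C(1+r). \tag{8}$$

Consider first $\widetilde{\mathbb P}$, and take $\rho=\rho_0$, $\delta=1/t$. The set (7) has measure at most $Ck^2\delta$; this is trivially true also when $8k\delta>1$. Since $\widetilde{\mathbb E}k^2\le C$ by Claim 3.2,

$$\widetilde{\mathbb P}\{\|G_\Lambda(x,x)\|>t\}\le C/t . \tag{9}$$

Now consider $\mathbb P$; we may assume that $t\ge W$. Let $\Pi_l$ be the projection of $\mathfrak h$ onto its $l$-th component. Since $\operatorname{Im}G_\Lambda(x,x)\ge0$, the inequality $\|\operatorname{Im}G_\Lambda(x,x)\|\ge t$ implies that $\|\Pi_lG_\Lambda(x,x)\Pi_l\|\ge t/W$ for some $l$.

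Fix $l$. Let $v$ be the $l$-th diagonal entry of $V_x$, and let $V^\circ=V_x-v\Pi_l$. On the range of $\Pi_l$, the operator $\Pi_l(Y+V^\circ)^{-1}\Pi_l$ is compact and has strictly positive imaginary part. Let $Y_l$ be its inverse. Then $Y_l$ is dissipative and independent of $v$, and the resolvent identity gives
$$\Pi_lG_\Lambda(x,x)\Pi_l=(Y_l+v)^{-1}.$$
Compression does not increase singular values, so $\nu(Y_l;r)$ also obeys the bound (8).

Apply the covering of (7) to $Y_l$, with $\delta=W/t$ and $\rho\ge1$. By (B), (C1) and Claim 3.2,
$$\mathbb P\{\|(Y_l+v)^{-1}\|\ge1/\delta\}\le C\rho^{-\kappa}+C\,\mathbb E\,k(k\delta)^\kappa\le C\rho^{-\kappa}+C\rho^2\delta^\kappa .$$
It remains to take $\rho=\delta^{-\kappa/4}$. ∎

### 3.4 Barriers: proof of Proposition 1.2

We show that a potential sampled from $\widetilde{\mathbb P}$ has the required properties with positive probability. A martingale argument in the spirit of Furstenberg [F] finds a site at which the potential hardly affects the averaged reflection operator. Analytic continuation then lets us send the potential at that site to infinity, which cuts the chain as in the work of Simon and Spencer [SS].

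Adding a constant to all the $v_x$ shifts the discrete spectrum. Hence, almost surely, $E$ is not an eigenvalue of $K_{\Lambda'}$ for any subinterval $\Lambda'\subset\Lambda$. Invertibility persists if absorbing terms $-ihP_x$, $h>0$, are added, because a null vector would have to vanish at the absorbing sites. By passing to the limit from the upper half-plane, we see that (9) holds for all these operators at the real energy $E$.

**Step 1: the reflection operator.** Let $\widehat G=(K_\Lambda-iP_p-iP_q-E)^{-1}$. We have
$$\operatorname{Im}\widehat G=\widehat G^*(P_p+P_q)\widehat G=\widehat G(P_p+P_q)\widehat G^* .$$
Consequently, for an absorbing site $w$ and any $x$,

$$\|\widehat G(w,x)\|^2,\ \|\widehat G(x,w)\|^2\le\|\widehat G(x,x)\| . \tag{10}$$

Moreover, the operator $\mathcal R=1+2i\widehat G(p,p)$ satisfies

$$\mathcal R^*\mathcal R=1-4\,\widehat G(q,p)^*\widehat G(q,p). \tag{11}$$

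For $p<u<q$ let $g=(K_{[p,u-1]}-iP_p-E)^{-1}$ and $\mathcal R_u=1+2ig(p,p)$. The same computation shows that $\mathcal R_u$ is an isometry and that $g$ satisfies (10) with $w=p$.

As a function of $v_u$, the operator $\mathcal R$ extends analytically to the lower half-plane, where it is still a contraction. At $v_u=-ih$ we have $\|\widehat G(u,u)\|\le1/h$. The identity
$$\widehat G(p,p)=g(p,p)+g(p,u-1)\,a_{u-1}\,\widehat G(u,u)\,a_{u-1}^*\,g(u-1,p)$$
therefore gives

$$\big\|\mathcal R|_{v_u=-ih}-\mathcal R_u\big\|\le2\min\big(1,\ \|g(u-1,u-1)\|/h\big). \tag{12}$$

By (9), the expectation of the right-hand side is at most $Ch^{-1/2}$.

**Step 2: transmission of a fixed vector.** Fix a unit vector $\varphi\in\mathfrak h$, and consider the martingale $m_u=\widetilde{\mathbb E}[\mathcal R\varphi\mid v_p,\dots,v_u]$. Its increments are orthogonal, so there is a deterministic $u\in(p,q)$ with
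$$\widetilde{\mathbb E}\|m_u-m_{u-1}\|^2\le\frac1{\ell-2}.$$
Given $v_p,\dots,v_{u-1}$, let $\Phi(v)$ be the average of $\mathcal R|_{v_u=v}\,\varphi-m_{u-1}$ over $v_{u+1},\dots,v_q$. This function is analytic in the lower half-plane and bounded by $2$. By bounded convergence, its boundary values on $\Sigma$ are almost everywhere equal to $m_u-m_{u-1}$.

On $\Sigma$, the Poisson kernel of the point $-ih$ is at least $\omega/|\Sigma|$, where
$$\omega=\frac{|\Sigma|\,h}{\pi(\rho_0^2+h^2)}\in(0,1).$$
The Poisson–Jensen inequality thus yields
$$\log\frac{\|\Phi(-ih)\|}2\le\frac\omega{|\Sigma|}\int_\Sigma\log\frac{\|\Phi(v)\|}2\,dv .$$
Two applications of Jensen's inequality give $\widetilde{\mathbb E}\|\Phi(-ih)\|\le2(\ell-2)^{-\omega/2}$.

The unit vector $\mathcal R_u\varphi$ and the right-hand side of (12) depend only on $v_p,\dots,v_{u-1}$. Hence
$$\widetilde{\mathbb E}\big(1-\|m_{u-1}\|\big)\le\widetilde{\mathbb E}\|\mathcal R_u\varphi-m_{u-1}\|\le2(\ell-2)^{-\omega/2}+Ch^{-1/2}.$$
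On the other hand, by (11),
$$4\,\widetilde{\mathbb E}\|\widehat G(q,p)\varphi\|^2=1-\widetilde{\mathbb E}\|\mathcal R\varphi\|^2\le1-\widetilde{\mathbb E}\|m_{u-1}\|^2\le2\,\widetilde{\mathbb E}\big(1-\|m_{u-1}\|\big).$$
Choosing first $h$ and then $\ell$ large, we conclude that

$$\widetilde{\mathbb E}\|\widehat G(q,p)\varphi\|^2\to0\quad(\ell\to\infty),\qquad\text{uniformly in }\varphi,\ p,\ E. \tag{13}$$

**Step 3: the operator norm.** Let $\Pi$ be the spectral projection of $D_p$ onto $[E-r,E+r]$, where $r>\rho_0$. It is deterministic and has rank at most $C_0(1+r)$. By (13), $\|\widehat G(q,p)\Pi\|\to0$ in probability for each fixed $r$. Further,
$$\widehat G(q,p)=-\widehat G(q,p+1)\,a_p^*\,(D_p+v_p-i-E)^{-1},$$
so (10) gives
$$\|\widehat G(q,p)(1-\Pi)\|\le\frac{\|\widehat G(p+1,p+1)\|^{1/2}}{r-\rho_0}.$$
Using (9) and taking $r$ large, we see that $\|\widehat G(q,p)\|\to0$ in probability, uniformly in $p$ and $E$.

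**Step 4: removing the absorption.** Let $G'=(K_\Lambda-iP_p-E)^{-1}$. Two applications of the resolvent identity give
$$G_\Lambda(q,p)=\big(1-iG'(q,q)\big)\,\widehat G(q,p)\,\big(1-iG_\Lambda(p,p)\big).$$
By (9) and Step 3, we can choose $\ell$ so that $\widetilde{\mathbb P}\{\|G_\Lambda(q,p)\|>\epsilon\}\le\frac18$. Also by (9), there is $M_0$, independent of $\ell$, such that each of $\|G_\Lambda(p,p)\|$ and $\|G_\Lambda(q,q)\|$ exceeds $M_0$ with probability at most $\frac18$.

Finally, if $\|G_\Lambda\|>R$, there is an eigenvalue within $1/R$ of $E$. At $z=E+i/R$ we then have $\|G_\Lambda(x,x)\|\ge R/2\ell$ for some $x$. By (9), this has probability at most $C\ell^2/R$, which is less than $\frac18$ for large $R$. Thus all the required bounds hold simultaneously with probability at least $\frac12$. ∎

### 3.5 Large deviations: proof of Proposition 1.3

We find many barriers in $(j,j')$. We then show that more than half of them are non-resonant when approached from the left, and more than half when approached from the right.

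**Choice of the constants.** Let $C_2=C_1+C_0(M_0+1)$ and $C_3=C_1+C_1/(1-\theta)$. Fix an integer $k\ge32(C_2+2C_3)$ and a set $S\subset\Sigma$ of $k$ points. Choose $\delta>0$ so small that Claim 3.1 applies to $S$ with $2\delta$ in place of $\delta$. Take $\ell$ and $R$ from Proposition 1.2 with $\epsilon=\delta/4$, and set $s_0=\delta/(16R^2)$. Finally, choose an integer $L$ with $(\ell+2)\theta^L\le\frac1{32}$.

Let $E=\operatorname{Re}z$. Call an interval $[p,q]$ of $\ell$ sites a *barrier* if $\|V_x-v_x\|\le s_0$ on it, where $(v_x)$ is the sequence given by Proposition 1.2 for this interval and this $E$. For a barrier, the resolvent identity shows that $g=G_{[p,q]}$, evaluated at $z$, satisfies

$$\|g(p,q)\|,\ \|g(q,p)\|\le\delta/2,\qquad\|g(p,p)\|,\ \|g(q,q)\|\le M_0+1,\qquad\|g\|\le2R . \tag{14}$$

**Active cores.** Pack $(j,j')$ with as many *cores* $[u,w]$ of $\ell+2$ sites as possible, separated from one another and from $j$ and $j'$ by *buffers* of at least $L$ sites. Consider the following distribution of the potential on a core:

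- the interior is conditioned to be a barrier;
- independently at each of $u$ and $w$, we choose $v\in S$ uniformly and condition the potential at that site to be within $\delta$ of $v\mathbb 1$.

By compactness, $\inf_{v\in\Sigma}\mu([v-s_0,v+s_0])>0$. Hence the true distribution on a core dominates $\pi_1$ times this one, where $\pi_1>0$ depends neither on the core nor on $z$. We may therefore sample the potential by declaring each core *active* with probability $\pi_1$, independently, and using the above distribution on the active cores and the complementary one on the others. (Gouëzel [G] uses such a decomposition to insert Schottky elements into a random walk.)

Outside an event of probability $Ce^{-c(j'-j)}$, the number $m$ of active cores is at least $c(j'-j)$. Denote them by $[u_i,w_i]$, $1\le i\le m$, from left to right. In addition to the potential outside $(j,j')$, we now condition on the set of active cores, on the potential in their interiors, and on the potential in the inactive cores. The remaining variables are independent, and those in the buffers have their original distribution.

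Let $[u,w]$ be an active core, and let $g$ be the Green function of its interior. The restriction of $G_\Lambda$ to the two sites $u,w$ is the inverse of

$$\begin{pmatrix}Y_u+V_u&-a_u\,g(u+1,w-1)\,a_{w-1}\\-a_{w-1}^*\,g(w-1,u+1)\,a_u^*&Y_w+V_w\end{pmatrix}, \tag{15}$$

where
$$Y_u=D_u-z-\Gamma_u^--a_u\,g(u+1,u+1)\,a_u^*$$
and $Y_w$ is defined symmetrically. Call the core *left-bad* if $\|(Y_u+V_u)^{-1}\|>1/\delta$, and *right-bad* if $\|(Y_w+V_w)^{-1}\|>1/\delta$.

Suppose that an active core is neither left-bad nor right-bad. By (14), the inverse of (15) has norm at most $2/\delta$. Thus $\|G_\Lambda(u,u)\|\le2/\delta$, and the Schur formula for the interior gives $\|G_\Lambda(u+1,u+1)\|\le2R+8R^2/\delta$. Set
$$M=2/\delta+2R+8R^2/\delta .$$
If $[j,j']$ is $(M,z)$-resonant, every active core is therefore left-bad or right-bad. By symmetry, it remains to estimate the probability that at least $m/2$ of them are left-bad.

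**Counting the left-bad cores.** Let $B_i$ be the indicator of the event that the $i$-th active core is left-bad. Let $\mathcal F_i$ be generated by the conditioned data and by $(V_x)_{x<u_i}$. Put
$$\xi_i=\frac{N^-_{u_i-1}+C_2}k\quad(1\le i\le m),\qquad\xi_{m+1}=0 .$$
The operator $Y_{u_i}$ is dissipative and $\mathcal F_i$-measurable. By (1), (4), (5) and (14), $\nu(Y_{u_i};2\rho_0+1)\le k\xi_i$. If $B_i=1$, the point $v\in S$ chosen at $u_i$ satisfies $\nu(Y_{u_i}+v;2\delta)\ge1$. Hence Claim 3.1 gives

$$\mathbb P\{B_i=1\mid\mathcal F_i\}\le\xi_i . \tag{16}$$

By Claim 3.2, crossing a core and the following buffer takes the value $N$ of $N^-$ to a value whose conditional expectation is at most
$$\theta^L\big(N+(\ell+2)C_1\big)+\frac{C_1}{1-\theta}\le\frac N{32}+C_3,$$
whatever the potential in the core. After one or more such crossings the bound is $N/32+2C_3$. By the choice of $k$,

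$$\mathbb E[\xi_{i+1}\mid\mathcal F_i,V_{u_i}]\le\frac{1+\xi_i}{32},\qquad\mathbb E\,\xi_1\le1+N_j^- . \tag{17}$$

From (16), $\mathbb E[16^{B_i}\mid\mathcal F_i]\le\min(16,\,1+16\xi_i)$. Together with (17), this yields
$$\mathbb E\big[16^{B_i}(1+16\xi_{i+1})\mid\mathcal F_i\big]\le\min(16,\,1+16\xi_i)\Big(\frac32+\frac{\xi_i}2\Big)\le2(1+16\xi_i).$$
Iterating, we get $\mathbb E\,16^{B_1+\dots+B_m}\le17\cdot2^m(1+N_j^-)$. By Markov's inequality,
$$\mathbb P\{B_1+\dots+B_m\ge m/2\}\le17\cdot2^{-m}(1+N_j^-).$$
The same bound holds for the right-bad cores, with $N_{j'}^+$ in place of $N_j^-$. The exponential moments of $N^\pm$ were bounded in Claim 3.2. ∎

## 4 On generalisations

**Other drives.** Under (C1), the constants in Theorem 2 depend only on $W$, $T$ and $\mu$. By conditioning, both theorems extend to random drives which satisfy (A) and are independent of $V$. Under (C1) they also hold for any uniformly bounded periodic hopping of finite range: grouping consecutive sites into blocks brings the operator to our form, and the $a_x$ are not required to be invertible.

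**Other distributions.** For distributions of finite support, a suitable drive destroys localisation altogether. The construction uses pulses that act identically at several detunings, as in ensemble control [LK].

**Proposition 4.1.** *Let $W=1$, and let $\mu$ have finite support. There are $T>0$ and a drive satisfying (A) such that $U(T,0)$ has purely absolutely continuous spectrum for every potential with values in $\operatorname{supp}\mu$.*

*Proof.* Let $\mathcal D=\operatorname{supp}\mu-\operatorname{supp}\mu$, and let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. Up to a scalar, an isolated bond with hopping $a$ has the Hamiltonian
$$h_\Delta(a)=\tfrac\Delta2\sigma_3+(\operatorname{Re}a)\sigma_1-(\operatorname{Im}a)\sigma_2,\qquad\Delta\in\mathcal D .$$
The Lie algebra generated by the elements $(ih_\Delta(a))_{\Delta\in\mathcal D}$, $|a|\le1$, contains $(i\Delta^k\sigma_l)_{\Delta\in\mathcal D}$ for all $k\ge0$ and all $l$. By polynomial interpolation, it is the whole Lie algebra of $SU(2)^{\mathcal D}$.

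If a family generates the Lie algebra of a compact connected Lie group, its one-parameter semigroups generate the group as a semigroup [JS]. Hence there is a piecewise constant function $a(t)$, of some duration $T/2$, whose propagator is $i\sigma_1$ for every $\Delta\in\mathcal D$.

Take $b_x\equiv0$. Apply this pulse first to the bonds $(2x,2x+1)$ and then to the bonds $(2x+1,2x+2)$, each time with the other bonds switched off. Up to phases, $U(T,0)$ maps $\delta_x$ to $\delta_{x+2}$ for even $x$ and to $\delta_{x-2}$ for odd $x$. It is thus unitarily equivalent to the direct sum of two bilateral shifts. ∎

This example violates both (B) and (C). We do not know whether Theorem 1 holds for the Bernoulli distribution under (C2), for instance in an alternating electric field. Our proof also gives no realistic estimate of the localisation length as $\Omega\to0$.
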